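\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\labelenumi}{$(\roman{enumi})$}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frA}{\mathfrak{A}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hur}{\mathrm{Hur}}

\begin{document}

\title[Homology of Non-Semisimple Quantum Representations]{Uniform Homology Bounds for Non-Semisimple Quantum Representations of Surface Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every modular category, semisimple or not, determines representations of surface braid groups whose dimension typically grows exponentially with the number $n$ of strands. We prove that their $i$-th homology has dimension at most $C^{i+1}(n+1)^d$ for all $i$ and $n$, where $d$ depends neither on $i$ nor on the genus, and that this dimension is eventually a quasi-polynomial in $n$. In genus zero the result holds for every object of every finite braided tensor category, in any characteristic. It applies in particular to Hurwitz spaces with coefficients in exterior algebras.
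\end{abstract}

\maketitle

\section{Introduction}

The ETQFT of a modular category $\calC$ constructed in \cite{D21} assigns a vector space to every closed surface with labeled marked points, one of which carries a projective label. Moving the other points turns these spaces into local systems on configuration spaces. Their rank is typically exponential in the number of points, which places them outside the classical theory of homological stability with polynomial coefficients. We show that their homology is nevertheless of polynomial size in each degree, with an estimate that is uniform in the degree.

Let us fix the terminology. A \textit{modular category} is a finite ribbon category with non-degenerate braiding, and it may be non-semisimple. We write $\calL$ for its coend and $|Y|$ for the Frobenius--Perron dimension of an object $Y$. An algebra in $\calC$ is \textit{simple} if it is non-zero and has no ideals other than $0$ and itself. A \textit{quasi-polynomial} is a polynomial in $n$ whose coefficients are periodic functions of $n$, and the zero quasi-polynomial has degree $-1$.

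Let $B_{g,n}$ be the $n$-strand braid group of a genus $g$ surface with one boundary component. For a non-zero object $X$ and a projective object $P$, this group acts on the state space $\calC(P,\calL^{\otimes g} \otimes X^{\otimes n})$, as recalled in Section~\ref{S:representations}. We set
\[
 h_i(g,n) := \dim H_i\bigl(B_{g,n};\calC(P,\calL^{\otimes g} \otimes X^{\otimes n})\bigr).
\]

\begin{theorem}\label{T:main}
Let $\calC$ be a modular category over an algebraically closed field of any characteristic. There exist an integer $d \geq -1$ and a constant $C$, depending only on $\calC$ and $X$, with the following properties.
\begin{enumerate}
 \item For all $i,g,n \geq 0$,
 \[
  h_i(g,n) \leq |P| \cdot |\calL|^g \cdot \bigl(C(g+1)\bigr)^{i+1} \cdot (n+1)^{\max(d,0)}.
 \]
 \item For fixed $i$ and $g$, the function $h_i(g,n)$ agrees for large $n$ with a quasi-polynomial of degree at most $d$. The degree equals $d$ when $i=g=0$ and $P$ is a projective generator.
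 \item If $d \leq 0$, then $h_i(g,n)$ is periodic in $n$ for $n \geq C(i+1)$, with a period independent of $i$, $g$, and $P$. If $d=-1$, it vanishes in this range.
 \item We have $d=-1$ if and only if every morphism from $X$ to a simple commutative algebra in $\calC$ is zero.
\end{enumerate}
For $g=0$, all four statements hold in every finite braided tensor category.
\end{theorem}

Neither factor in $(i)$ can be removed. If $X$ is a complex vector space of dimension $m \geq 2$ with the flip as braiding, then $H_0(B_{0,n};X^{\otimes n})$ grows like $n^{m-1}$, while $H_{n-1}(B_{0,n};X^{\otimes n})$ contains the degree $n$ part of a free Lie superalgebra on $m$ generators. When $|X|>1$, statement $(i)$ shows that the homology in degrees $i \leq \varepsilon n$ is exponentially smaller than $|X|^n$, for $\varepsilon>0$ small enough in terms of $\calC$, $X$, and $g$.

Non-semisimple categories also encode classical local systems. Let $\Gamma$ be a finite group, $\mathfrak{c} \subset \Gamma$ a conjugation-invariant subset, and $E$ a finite-dimensional representation of $\Gamma$. The Hurwitz space $\Hur_n$ is the homotopy quotient of $\mathfrak{c}^n$ by the braid group. A tuple $(\gamma_1,\ldots,\gamma_n)$ makes $E$ a module over the free group of rank $n$. The cocycles that restrict to coboundaries on each generator form the space $\bigoplus_l (1-\gamma_l)E$, and these spaces are the fibers of a local system $\calZ$ on $\Hur_n$.

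\begin{corollary}\label{C:Hurwitz}
In characteristic different from $2$, there exist $C$ and $d$ such that
\[
 \dim H_i\bigl(\Hur_n;{\textstyle\bigwedge^{\bullet}} \calZ\bigr) \leq C^{i+1}(n+1)^d
\]
for all $i,n \geq 0$. For each $i$, the left-hand side is eventually a quasi-polynomial in $n$.
\end{corollary}

The result has limits. For $d \geq 1$ we obtain no estimate for the point from which $h_i(g,n)$ is quasi-polynomial, and we do not compute the stable values. The method also says nothing about the faithfulness of these representations.

\subsection{Survey of previous literature}

The representations considered here go back to Lyubashenko \cite{L94}. They were realized by TQFTs in \cite{DGGPR19,DGGPR20}, and these TQFTs were extended to circles in \cite{D21}. Homological stability for surface braid groups with polynomial coefficients is due to Randal-Williams and Wahl \cite{RW17}, see also \cite{K19}.

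The study of exponential coefficients began with the work of Ellenberg, Venkatesh, and Westerland \cite{EVW16} on Hurwitz spaces, which Randal-Williams recast in terms of Koszul duality \cite{R19}. We borrow from \cite{EVW16} the Koszul complex and the way it controls homology. Finite generation and polynomial growth for more general Hurwitz spaces were studied by Bianchi and Miller \cite{BM23} and by Davis and Schlank \cite{DS23}, and surfaces of positive genus by Ellenberg and Landesman \cite{EL23}. Vanishing theorems for braided vector spaces are due to Ellenberg and Shusterman \cite{ES}.

The closest precedent for the uniform estimate is the work of Ellenberg, Tran, and Westerland \cite{ETW17}. They identified braid group homology with the cohomology of a quantum shuffle algebra, and obtained a bound of this shape for Hurwitz spaces with constant coefficients. This is the case $E=0$ of Corollary~\ref{C:Hurwitz}. For $\Gamma$ of order $2$ and $E$ a sum of sign representations, much more precise information follows from \cite{BDPW23,MPPR24}.

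The arguments for Hurwitz spaces use the combinatorics of conjugacy classes to control the ring of components. For a general object $X$ we use a polynomial identity instead, found by a counting argument in the style of Regev \cite{Re72}. From it we deduce the Noetherian property that we need, by an induction modeled on those of \cite{ATV90,ASZ99}. Hilbert basis theorems in symmetric tensor categories are discussed in \cite{V15,C23}.

\subsection{Outline of the proof}

The coinvariants $A_n := H_0(B_{0,n};X^{\otimes n})$ form a commutative algebra $A$ in $\calC$, and $d$ is the degree of its growth. Every $A$-module $M$ has a Koszul complex $K(M)$, introduced in Section~\ref{S:Koszul}.

In Section~\ref{S:Noetherian} we show that $A$-modules are the modules over an ordinary ring with a polynomial identity. Central elements in prime quotients of this ring provide an induction principle. It shows that $A$ is Noetherian, and that the homology of $K(A)$ lies within a bounded distance of a line.

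Section~\ref{S:uniform} proves statement $(i)$. The main step is an inequality that bounds the homology of all braid groups at once in terms of $A$ and $K(A)$. Section~\ref{S:stability} proves $(ii)$ and $(iii)$ using the arc complex, and Section~\ref{S:identification} proves $(iv)$ and Corollary~\ref{C:Hurwitz}.

\subsection*{Conventions}

The field $\Bbbk$ is algebraically closed, and $\calC$ is a finite braided tensor category over $\Bbbk$, with braiding $c$. It is assumed to be modular whenever $g>0$. We suppress associators, and write $B_n := B_{0,n}$.

\section{Braid group representations from modular categories}\label{S:representations}

In this section, we lift the representations of Theorem~\ref{T:main} from vector spaces to objects of $\calC$.

\subsection{Homology with coefficients in an object}

The tensor product of $\calC$ is exact. The function $Y \mapsto |Y|$ is additive on exact sequences, multiplicative on tensor products, and at least $1$ on non-zero objects \cite{EGNO15}. In particular,
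\begin{equation}\label{E:hom_bound}
 \dim \calC(Y,Z) \leq |Y| \cdot |Z|.
\end{equation}
Suppose a group $G$ with a finite classifying space acts on $Y \in \calC$. A finite free resolution of the trivial module then defines objects $H_i(G;Y) \in \calC$. For $P$ projective, and for $Z$ with trivial action, we have
\[
 \calC(P,H_i(G;Y)) \cong H_i(G;\calC(P,Y)), \qquad H_i(G;Y \otimes Z) \cong H_i(G;Y) \otimes Z.
\]

\subsection{Surface braid groups}

Let $\Sigma$ be a genus $g$ surface with one boundary component, equipped with a nowhere vanishing vector field that is constant near a boundary interval. Attaching a disc with $k$ marked points along this interval gives homomorphisms $B_{g,m} \times B_k \to B_{g,m+k}$.

Mark $n$ positive points of $\Sigma$, labeled by $X$ and framed by the vector field. Cap off $\Sigma$ with a disc containing one negative point labeled by $P$. A braid in $\Sigma \times [0,1]$ defines a decorated cylinder over the capped surface, so $B_{g,n}$ acts on its state space. This action is linear, because cylinders with a fixed Lagrangian compose without signature defect.

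\begin{proposition}\label{P:action}
The group $B_{g,n}$ acts on the object $\calL^{\otimes g} \otimes X^{\otimes n}$ in such a way that:
\begin{enumerate}
 \item the state space is equivariantly isomorphic to $\calC(P,\calL^{\otimes g} \otimes X^{\otimes n})$;
 \item the image of $(\gamma,\beta) \in B_{g,m} \times B_k$ acts as $\gamma \otimes \beta$, where $\beta$ acts on $X^{\otimes k}$ through the braiding.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Section~4]{DGGPR19}, the state space of a connected genus $g$ surface is dual to $\calC(\calL^{\otimes g} \otimes V,\one)$, where $V$ is the tensor product of the labels, dualized at negative points. This identification is compatible with ribbon graphs inserted over a disc containing the marked points. The modified trace pairing rewrites our state space as $\calC(P,\calL^{\otimes g} \otimes X^{\otimes n})$.

Braids in $\Sigma$ commute with coupons on the strand labeled by $P$, so their action is natural in $P$. Since $\calC$ has enough projectives, it comes from a unique action on the object. This proves $(i)$.

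The compatibility with ribbon graphs gives the action of $\beta$. The braid $\gamma$ is supported away from a disc containing the last $k$ points and the point labeled by $P$. Fusing these points replaces $P$ by $P \otimes (X^{\otimes k})^*$, so $\gamma$ acts as $\gamma \otimes \id$.
\end{proof}

For $g=0$ we simply use the action of $B_n$ on $X^{\otimes n}$, which is defined in any braided category.

\section{Symmetric algebras and Koszul complexes}\label{S:Koszul}

In this section, we adapt the complex of \cite{EVW16} to our setting. Let
\[
 A := \bigoplus_{n \geq 0} A_n, \qquad A_n := H_0(B_n;X^{\otimes n}).
\]
This is a graded algebra in $\calC$, generated by $A_1=X$, and its product $m$ satisfies $m \circ c=m$. We refer to the grading as the \textit{weight}.

A \textit{module} will mean a graded right $A$-module $M=\bigoplus_n M_n$, with $M_n \in \calC$ and $M_n=0$ for $n \ll 0$. Such a structure amounts to morphisms $\mu : M_n \otimes X \to M_{n+1}$ whose double composite is invariant under $\id \otimes c_{X,X}$. A module is \textit{finitely generated} if it is a quotient of a finite sum of shifts of modules $Y \otimes A$ with $Y \in \calC$. Equivalently, $M/MA_+$ has finite length.

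The \textit{Koszul complex} $K(M)$ has terms and differential
\[
 K_j(M)_n := M_{n-j} \otimes X^{\otimes j}, \qquad \partial_j := \sum_{l=1}^j (-1)^{l-1} d_l,
\]
where
\[
 d_l := (\mu \otimes \id) \circ (\id_M \otimes c_{X^{\otimes (l-1)},X} \otimes \id).
\]
The braid relations and the invariance of the double action give the simplicial identities for the $d_l$. The functor $K$ is exact, and $H_0K(M)=M/MA_+$.

We call $M$ \textit{stably Noetherian} if $Y \otimes M$ satisfies the ascending chain condition on submodules for every $Y \in \calC$. This property passes to submodules, quotients, and extensions.

\begin{lemma}\label{L:homotopy}
The complex $K(M)$ is a complex of modules, $K_j(M)$ is isomorphic to a shift of $X^{\otimes j} \otimes M$, and $A_+$ annihilates $H_jK(M)$. If $M$ is stably Noetherian, then each $H_jK(M)$ has finite length.
\end{lemma}

\begin{proof}
Let $X$ act on $M \otimes Y$ by $(\mu \otimes \id) \circ (\id \otimes c_{Y,X})$. Then $c_{Y,M} : Y \otimes M \to M \otimes Y$ is an isomorphism of modules. Each $d_l$ is a module map, by naturality of $c$ and invariance of the double action.

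The action $K_j(M) \otimes X \to K_j(M)$ is exactly $d_{j+1}$, and
\[
 \partial_{j+1} = \partial_j \otimes \id_X + (-1)^j d_{j+1}.
\]
Hence $X$ sends cycles to boundaries. If $M$ is stably Noetherian, then $H_jK(M)$ is a Noetherian module annihilated by $A_+$, so it has finite length.
\end{proof}

\section{Polynomial identities and Noetherianity}\label{S:Noetherian}

In this section, we establish the structure of finitely generated modules. Let $\Pi$ be the sum of the projective covers of the simple objects of $\calC$, and set
\[
 \Lambda := \mathrm{End}_A(\Pi \otimes A) = \bigoplus_{n \geq 0} \calC(\Pi,\Pi \otimes A_n).
\]
The shifts of $\Pi \otimes A$ are projective generators. Therefore
\[
 M \longmapsto \underline{M} := \bigoplus_n \calC(\Pi,M_n)
\]
is an equivalence onto the category of graded right $\Lambda$-modules that are bounded below and finite-dimensional in each weight. Since $\Pi \otimes A_+$ is generated in weight $1$, the algebra $\Lambda$ is generated by $\Lambda_0$ and $\Lambda_1$.

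\begin{lemma}\label{L:PI}
The algebra $\Lambda$ satisfies a polynomial identity.
\end{lemma}

\begin{proof}
Put $W := \Pi^* \otimes \Pi$, with coproduct $\Delta := \id \otimes \mathrm{coev} \otimes \id$. Duality identifies $\Lambda_n$ with $\calC(W,A_n)$, and the product of $\Lambda$ with the convolution $m \circ (f \otimes f') \circ \Delta$.

Let $f_1,\ldots,f_r$ be homogeneous elements, and let $\sigma$ be a permutation. By naturality of the braiding and commutativity of $A$, there is a braid $\beta_\sigma \in B_r$, depending only on $\sigma$, such that
\[
 f_{\sigma(1)} \cdots f_{\sigma(r)} = m^{(r)} \circ (f_1 \otimes \cdots \otimes f_r) \circ \beta_\sigma \circ \Delta^{(r)}.
\]
The $r!$ morphisms $\beta_\sigma \circ \Delta^{(r)}$ lie in $\calC(W,W^{\otimes r})$, which has dimension at most $|W|^{r+1}$ by \eqref{E:hom_bound}. For large $r$ they are linearly dependent, and any linear relation among them is a multilinear identity of $\Lambda$.
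\end{proof}

We use the following standard properties of a finitely generated algebra with a polynomial identity, see \cite[Chapter~13]{MR01} and \cite{B84}.
\begin{itemize}
 \item[(a)] Its Jacobson radical is nilpotent, and its simple modules are finite-dimensional.
 \item[(b)] It satisfies the ascending chain condition on prime ideals. Every proper ideal has finitely many minimal primes, and contains a product of them.
 \item[(c)] In each prime quotient, every non-zero ideal contains a non-zero central element.
\end{itemize}
Minimal primes over a graded ideal are graded. In (c), the central element can be chosen homogeneous if the prime and the ideal are graded.

\begin{lemma}\label{L:prime}
Every non-zero module $M$ contains a non-zero finitely generated submodule $N$ such that the annihilator $\frp$ of $\underline{N}$ is prime, and every non-zero homogeneous central element of $\Lambda/\frp$ acts injectively on $\underline{N}$. Either $N$ has finite length, or it has an injective endomorphism of positive weight.
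\end{lemma}

\begin{proof}
By (b), some product of graded primes annihilates $\underline{M}$, so one of them annihilates a non-zero graded submodule. Choose a graded prime $\frp$ that is maximal with this property, and a non-zero cyclic graded submodule $\underline{N}$ annihilated by it.

Every non-zero graded submodule of $\underline{N}$ has annihilator exactly $\frp$. Otherwise, (b) would give a product of strictly larger graded primes annihilating it, against maximality. A non-zero homogeneous central element of $\Lambda/\frp$ annihilates its own kernel on $\underline{N}$, so this kernel is zero.

If $\Lambda_+ \subset \frp$, then $\underline{N}$ is finite-dimensional. Otherwise, apply (c) to the image of $\Lambda_+$.
\end{proof}

\begin{proposition}\label{P:Noetherian}
Every finitely generated module is stably Noetherian.
\end{proposition}

\begin{proof}
It suffices to treat $A$. We begin with two observations.

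First, if $A/I$ is stably Noetherian, then the submodule $I$ is finitely generated. This follows from Lemma~\ref{L:homotopy} and the exact sequence
\[
 H_1K(A/I) \to H_0K(I) \to H_0K(A)=\one.
\]

Second, if $z$ is an endomorphism of positive weight of a module $N$, and $N/zN$ is Noetherian, then so is $N$. Indeed, for a submodule $U \subset N$, let $U_j$ be the image of $(z^j)^{-1}(U)$ in $N/zN$. The $U_j$ increase and stabilize, so some finitely generated $U' \subset U$ has $U'_j=U_j$ for all $j$. Then $U \cap z^jN \subset U'+(U \cap z^{j+1}N)$ for all $j$. In each weight $z^jN$ vanishes for large $j$, so $U=U'$. Applying this to $\id_Y \otimes z$ gives the same statement for the stable property.

Suppose now that $A$ is not stably Noetherian. By the first observation and Zorn's lemma, there is a maximal submodule $I$ such that $M := A/I$ is not stably Noetherian. Take $N \subset M$ as in Lemma~\ref{L:prime}. Then $M/N$ is stably Noetherian. If $N$ has finite length, it is stably Noetherian too. Otherwise it has an injective endomorphism $z$ of positive weight, and $N/zN \subset M/zN$ is stably Noetherian, hence so is $N$. In both cases $M$ is stably Noetherian, a contradiction.
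\end{proof}

The next statement supplies the quantitative input for the rest of the paper.

\begin{proposition}\label{P:regularity}
Let $M$ be a finitely generated module.
\begin{enumerate}
 \item For every simple object $S$, the multiplicity $[M_n:S]$ is eventually a quasi-polynomial in $n$.
 \item There is a constant $b$ such that $H_jK(M)_n=0$ for all $j$ and all $n>j+b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\calP$ be the class of finitely generated modules satisfying both statements. It contains the modules of finite length. If it contains two terms of a short exact sequence, it contains the third.

Suppose that $z$ is an injective endomorphism of weight $e>0$ of a finitely generated module $N$, and that $N/zN \in \calP$. We claim that $N \in \calP$. Statement $(i)$ follows from
\[
 [N_{n+e}:S]-[N_n:S]=[(N/zN)_{n+e}:S].
\]
For $(ii)$, let $b$ be a constant for $N/zN$, and consider the exact sequence
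\[
 H_{j+1}K(N/zN)_{n+e} \to H_jK(N)_n \xrightarrow{\ z\ } H_jK(N)_{n+e}.
\]
The first term vanishes for $n>j+b$. For such $n$, the object $H_jK(N)_n$ thus embeds in $H_jK(N)_{n+re}$ for every $r \geq 0$. The latter vanishes for large $r$ by Lemma~\ref{L:homotopy} and Proposition~\ref{P:Noetherian}. This proves the claim.

By Noetherian induction, we may assume that $M \neq 0$ and that all its proper quotients lie in $\calP$. Take $N \subset M$ as in Lemma~\ref{L:prime}, so that $M/N \in \calP$. If $N$ has finite length, we are done. Otherwise $M/zN \in \calP$, hence $N/zN \in \calP$. The claim gives $N \in \calP$, and so $M \in \calP$.
\end{proof}

We define $d$ as the degree of the quasi-polynomial that eventually gives the length of $A_n$. Every finitely generated module $M$ then satisfies $|M_n|=O(n^d)$, and has finite length if $d=-1$.

\section{The uniform bound}\label{S:uniform}

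In this section, we prove Theorem~\ref{T:main}$(i)$, first for the disc and then for all surfaces. Set $a_n := \max_{k \leq n}|A_k|$.

\subsection{The cobar model}

We work with complexes in $\calC$ that carry a weight grading, and are bounded in each weight. All weights and homological degrees are non-negative. For such a complex $M$, put
\[
 p(M) := \sum_{i,n} |H_i(M)_n| \, t^i s^n.
\]
Inequalities between series are understood coefficientwise. The series $p$ is subadditive on short exact sequences and multiplicative on tensor products.

Let $\frA := \bigoplus_n X^{\otimes n}$, with $X^{\otimes n}$ in weight $n$ and homological degree $n$. It is a coalgebra. The component $X^{\otimes (k+l)} \to X^{\otimes k} \otimes X^{\otimes l}$ of its coproduct is the signed sum of the positive braid lifts of all $(k,l)$-unshuffles.

Let $R$ be the cobar construction of $\frA$. This is the differential graded algebra freely generated by the objects $X^{\otimes n}$, for $n \geq 1$, placed in weight $n$ and degree $n-1$. Its weight $n$ part is the Salvetti, or Fox--Neuwirth, complex of $B_n$ with coefficients in $X^{\otimes n}$ \cite{S94,ETW17}. That complex comes from a free resolution over $\Bbbk B_n$, so it applies to objects of $\calC$, and
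\[
 H_i(R)_n \cong H_i(B_n;X^{\otimes n}), \qquad H_0(R)=A.
\]

For a right dg $R$-module $M$ and a left dg $R$-module $N$, let $M \star N$ be the twisted tensor product $M \otimes \frA \otimes N$ defined by the canonical twisting morphism $\frA \to R$. It is exact in both variables, and associative on bimodules. The standard contractions \cite[Section~2.2]{LV12} give quasi-isomorphisms $M \star R \simeq M$ and $R \star N \simeq N$.

We view $\one$ as a bimodule through the augmentation. Only the generator $X$ of $R$ acts non-trivially on $A$, and therefore $A \star \one=K(A)$, up to the sign of the differential.

\begin{lemma}\label{L:product}
We have $p(M \star N) \leq p(M \star \one) \cdot p(N)$.
\end{lemma}

\begin{proof}
Filter $N$ by its submodules $N_{\geq n}$. This filtration is finite in each total weight. The algebra $R$ acts on the quotient $N_n$ through the augmentation, so $M \star N_n=(M \star \one) \otimes N_n$.
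\end{proof}

The next argument is modeled on Serre's bound for the Poincar\'e series of a local ring.

\begin{theorem}\label{T:disc}
There is a constant $\kappa$ such that $|H_i(B_n;X^{\otimes n})| \leq \kappa^i a_n$ for all $i,n \geq 0$.
\end{theorem}

\begin{proof}
Let $I$ be the kernel of $R \to A$. It is a dg bimodule concentrated in weights at least $2$, and $H_0(I)=0$. Put $q := p(I \star \one)$, and define $I^{(0)} := R$ and $I^{(r+1)} := I^{(r)} \star I$.

Since $p(R \star \one)=1$, Lemma~\ref{L:product} gives $p(I^{(r)} \star \one) \leq q^r$ by induction. The exact sequence
\[
 0 \to I^{(r+1)} \to I^{(r)} \star R \to I^{(r)} \star A \to 0
\]
and the same lemma give
\[
 p(I^{(r)}) \leq p(I^{(r+1)}) + q^r p(A).
\]
As $I^{(r)}$ is concentrated in weights at least $2r$, we can sum over $r$ and obtain
\begin{equation}\label{E:Serre}
 p(R) \leq p(A) \sum_{r \geq 0} q^r.
\end{equation}

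It remains to estimate $q$. We have $H_0(I \star \one)=0$, because $H_0(I)=0$. For $j \geq 1$, the quasi-isomorphism $R \star \one \simeq \one$ gives
\[
 H_j(I \star \one) \cong H_{j+1}K(A).
\]
In weight $n$, this is a subquotient of $A_{n-j-1} \otimes X^{\otimes (j+1)}$. By Proposition~\ref{P:regularity}$(ii)$, it vanishes unless $n-j-1 \leq b$, for a constant $b$ independent of $j$. Writing $D := |X|$ and $u := \sum_{k \leq b}|A_k|$, we find
\[
 q|_{s=1} \leq \sum_{j \geq 1} uD^{j+1}t^j.
\]
Hence, with $\kappa := D+uD^2$,
\[
 \sum_{r \geq 0} q^r|_{s=1} \leq \frac{1-Dt}{1-\kappa t} \leq \sum_{i \geq 0} \kappa^i t^i.
\]
Taking the coefficient of $t^is^n$ in \eqref{E:Serre} proves the theorem.
\end{proof}

\subsection{Positive genus}

\begin{proof}[Proof of Theorem~\ref{T:main}$(i)$]
Choose $2g$ disjoint properly embedded arcs that cut $\Sigma$ into a disc. The space of unordered configurations of $n$ interior points is a classifying space for $B_{g,n}$. Let $U_j$ be the open set of configurations with at most $j$ points on the arcs.

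The stratum $U_j \smallsetminus U_{j-1}$ is a closed submanifold of $U_j$ of codimension $j$, with trivial normal bundle. It has at most $(2g)^j$ components. Each is the product of $\mathbb{R}^j$ with the configuration space of $n-j$ points in a disc.

The fundamental group of a component braids $n-j$ points inside an embedded disc, while the remaining points stay fixed. It is therefore conjugate in $B_{g,n}$ to the braid group of the last $n-j$ points, whose action is given by Proposition~\ref{P:action}$(ii)$. The Thom isomorphism and the exact sequences of the pairs $(U_j,U_{j-1})$ yield
\[
 h_i(g,n) \leq \sum_{j=0}^{\min(i,n)} (2g)^j \dim \calC\bigl(P,\calL^{\otimes g} \otimes X^{\otimes j} \otimes H_{i-j}(B_{n-j};X^{\otimes (n-j)})\bigr).
\]
By \eqref{E:hom_bound} and Theorem~\ref{T:disc}, this is at most
\[
 |P| \cdot |\calL|^g \cdot (\kappa+2g|X|)^i \cdot a_n.
\]
Finally, $a_n=O((n+1)^{\max(d,0)})$.
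\end{proof}

\section{Stability}\label{S:stability}

In this section, we fix $g$ and study the graded objects
\[
 M^i := \bigoplus_{n \geq 0} H_i(B_{g,n};\calL^{\otimes g} \otimes X^{\otimes n}).
\]
Proposition~\ref{P:action} gives morphisms $M^i_n \otimes X^{\otimes k} \to M^i_{n+k}$. They are $B_k$-invariant, because $B_k$ centralizes $B_{g,n}$ and inner automorphisms act trivially on homology. Thus $M^i$ is a module.

\subsection{Finite generation}

\begin{lemma}\label{L:spectral}
For every $n$ there is a first quadrant homological spectral sequence with $E^2_{j,i}=H_jK(M^i)_n$, and with $E^\infty_{j,i}=0$ for $i+j<n$.
\end{lemma}

\begin{proof}
Consider the semi-simplicial set whose $(j-1)$-simplices are the cosets $B_{g,n}/B_{g,n-j}$, for $1 \leq j \leq n$. Its $l$-th face map is induced by right multiplication by $\beta_l^{-1}$, where $\beta_l$ is the positive braid bringing the $l$-th of the last $j$ strands to the first of these positions.

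This is the complex of arcs joining the boundary to the marked points. It is $(n-2)$-connected, see \cite[Section~7]{HW10} and \cite[Section~5.6]{RW17}. Its augmented chain complex, with $\Bbbk[B_{g,n}/B_{g,n-j}]$ in degree $j$, is therefore exact in degrees below $n$.

Tensor this complex with $\calL^{\otimes g} \otimes X^{\otimes n}$ and take hyperhomology of $B_{g,n}$. By Shapiro's lemma,
\[
 E^1_{j,i} = H_i(B_{g,n-j};\calL^{\otimes g} \otimes X^{\otimes n}) = M^i_{n-j} \otimes X^{\otimes j}.
\]
The $l$-th face map induces the action of $\beta_l$ followed by stabilization, which is $d_l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}$(ii)$]
We show by induction that $M^i$ is finitely generated. If this holds in degrees below $i$, then Lemma~\ref{L:homotopy} and Proposition~\ref{P:Noetherian} show that $E^2_{r,i-r+1}$ vanishes for large $n$, for every $r \geq 2$. These are the only possible sources of differentials with target in position $(0,i)$. Lemma~\ref{L:spectral} then gives $H_0K(M^i)_n=0$ for large $n$, so $M^i$ is finitely generated.

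Since $h_i(g,n)=\dim \calC(P,M^i_n)$ is a linear combination of multiplicities of simple objects, Proposition~\ref{P:regularity}$(i)$ shows that it is eventually quasi-polynomial. Its degree is at most $d$, because $|M^i_n|=O(n^d)$. For $i=g=0$ we have $M^0=A$, which gives the last claim.
\end{proof}

\subsection{The linear range}

We now assume $d \leq 0$, so that $\dim \underline{M}_n$ is bounded for every finitely generated module $M$.

\begin{lemma}\label{L:parameter}
There is a homogeneous element $z \in \Lambda$, of some weight $e>0$, which acts bijectively in large weights on $\underline{M}$ for every finitely generated module $M$. It can be chosen to commute with the projections of $\Pi$ onto its indecomposable summands.
\end{lemma}

\begin{proof}
An injective operator of positive weight on a graded space with bounded dimensions is bijective in large weights. Together with (c), this shows that every proper graded quotient of a graded prime quotient of $\Lambda$ is finite-dimensional. Hence the graded primes of infinite codimension are minimal, and there are finitely many of them, say $\frp_1,\ldots,\frp_k$.

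By (c), we can choose a homogeneous element $z_l \in \Lambda_+ \cap \bigcap_{l' \neq l} \frp_{l'}$ whose image in $\Lambda/\frp_l$ is central and non-zero. Let $z$ be a sum of powers of the $z_l$ of equal weight. If $k=0$, take $z=0$ and $e=1$. Replacing $z$ by $\sum_\pi \pi z \pi$, where $\pi$ runs over the projections, does not change its images in the $\Lambda/\frp_l$.

Every submodule $N$ produced by Lemma~\ref{L:prime} either has finite length or is such that $z$ is injective on $\underline{N}$. In both cases $z$ is bijective on $\underline{N}$ in large weights. Noetherian induction concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}$(iii)$]
Call a module $M$ \textit{$w$-regular} if $z$ acts bijectively from weight $n$ to weight $n+e$ on $\underline{Y \otimes M}$, for all $n \geq w$ and all $Y \in \calC$. Since $Y \otimes \Pi$ is projective for every $Y$, Lemma~\ref{L:parameter} provides $w_0 \geq 0$ such that $\Pi \otimes A$ is $w_0$-regular. The cokernel of a map between $w$-regular modules is $w$-regular.

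Suppose that $H_0K(M)$ and $H_1K(M)$ vanish in weights above $\delta$. Choose a surjection onto $M$ from a finite sum $F$ of shifts of $\Pi \otimes A$ by at most $\delta$, and let $M'$ be its kernel. The exact sequence
\[
 H_1K(M) \to H_0K(M') \to H_0K(F)
\]
shows that $M'$ is also generated in weights at most $\delta$. Hence $M$ is $(\delta+w_0)$-regular.

It follows that $z$ is bijective on $\underline{H_jK(M)}$ in weights $n>\delta+w_0+j$. It also acts as zero there, by Lemma~\ref{L:homotopy}. Therefore
\begin{equation}\label{E:vanishing}
 H_jK(M)_n=0 \qquad \text{for } n>\delta+w_0+j.
\end{equation}

We claim that $\delta_i := (w_0+3)i+1$ is a valid choice of $\delta$ for $M^i$, and we argue by induction. Let $j \in \{0,1\}$ and $n>\delta_i$. Then $i+j<n$, so $E^\infty_{j,i}=0$, and no differential leaves $E^r_{j,i}$ for $r \geq 2$. The incoming differentials start at subquotients of $H_{j+r}K(M^{i-r+1})_n$. These vanish by \eqref{E:vanishing}, because
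\[
 \delta_{i-r+1}+w_0+j+r \leq \delta_i.
\]
Thus $E^2_{j,i}=0$, as claimed.

So $M^i$ is $(\delta_i+w_0)$-regular. Since $z$ commutes with the projections, each multiplicity $[M^i_n:S]$ has period $e$ for $n \geq \delta_i+w_0$. If $d=-1$, these multiplicities are eventually zero, and so they vanish throughout this range.
\end{proof}

\section{The vanishing criterion and Hurwitz spaces}\label{S:identification}

In this section, we prove the two remaining statements of the introduction.

\subsection{Commutative algebras}

We use the main theorem of \cite{CSZ25}: an algebra in a finite tensor category with no non-zero nilpotent ideals is a finite product of simple algebras.

\begin{proof}[Proof of Theorem~\ref{T:main}$(iv)$]
Suppose $d=-1$, and let $f : X \to Q$ be a morphism to a simple commutative algebra. It extends to an algebra map $A \to Q$. As $A_n=0$ for large $n$, and $Q$ is commutative, the ideal generated by the image of $f$ is nilpotent. It is therefore zero.

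Suppose $d \geq 0$. Then $\Lambda_+$ is not nilpotent. By (a), some finite-dimensional simple $\Lambda$-module is not annihilated by $\Lambda_+$. Under the ungraded version of the equivalence of Section~\ref{S:Noetherian}, it corresponds to a simple $A$-module $N \in \calC$ on which $X$ acts non-trivially.

Let $Q$ be the image of $A$ in the internal endomorphism algebra of $N$. It is a commutative algebra in $\calC$. Every non-zero ideal $J \subset Q$ satisfies $NJ=N$, so it is not nilpotent. Hence $Q$ is a product of simple commutative algebras, and $X$ maps non-trivially to one of them.
\end{proof}

\subsection{Hurwitz spaces}

\begin{proof}[Proof of Corollary~\ref{C:Hurwitz}]
Consider the cocommutative Hopf superalgebra $H := \bigwedge^\bullet E \rtimes \Bbbk\Gamma$, with $E$ odd and primitive. It is the algebra of distributions on the finite supergroup $E \rtimes \Gamma$. Finite-dimensional Yetter--Drinfeld supermodules over $H$ form a finite braided tensor category $\calC$, in which $|Y|$ is the dimension of the underlying vector space.

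Conjugation by $v \in E$ sends $(x,\gamma)$ to $(x+(1-\gamma)v,\gamma)$. Consequently,
\[
 X := \bigoplus_{\gamma \in \mathfrak{c}} {\textstyle\bigwedge^\bullet}\bigl((1-\gamma)E\bigr) \cdot \gamma \subset H
\]
is a subcoalgebra stable under the adjoint action, and so it is an object of $\calC$.

Its braiding is induced by the Hurwitz move $(y,y') \mapsto (yy'y^{-1},y)$. Over $(\gamma_1,\gamma_2)$, this move acts on the odd coordinates by the linear map
\[
 (x_1,x_2) \longmapsto (x_1+\gamma_1x_2-\gamma_1\gamma_2\gamma_1^{-1}x_1,\ x_1),
\]
which is the action of the braid generator on cocycles. Thus $X^{\otimes n}$ is the sum of the fibers of $\bigwedge^\bullet \calZ$ over $\mathfrak{c}^n$, with its natural action of $B_n$. By Shapiro's lemma,
\[
 \dim H_i\bigl(\Hur_n;{\textstyle\bigwedge^\bullet} \calZ\bigr) = |H_i(B_n;X^{\otimes n})|.
\]
The bound is now Theorem~\ref{T:disc}. Eventual quasi-polynomiality follows from the finite generation proved in Section~\ref{S:stability} and from Proposition~\ref{P:regularity}$(i)$.
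\end{proof}

\end{document}
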